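\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Prill's problem and very ampleness\\ on \'etale coverings of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every complex curve of genus at least two has a finite \'etale
covering on which all of its line bundles of positive degree become very
ample, to any prescribed order. In particular, Prill's problem has a negative
answer for every such curve.
\end{abstract}

\section*{Introduction}

Consider a finite covering $f:X\to Y$ of smooth projective curves, where $Y$
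has genus $g\ge2$. A point of $Y$ does not move in a linear series.
\emph{Prill's problem}, recorded in \cite[Chapter~VI, Exercise~D]{ACGH}, asks
whether the same holds for a general fibre of $f$, that is, whether
\[
   h^0\bigl(X,f^*\cO_Y(y)\bigr)=1\qquad\text{for general }y\in Y .
\]
Riemann--Roch supplies no further sections, since the Euler characteristic of
this bundle is at most $(2-g)\deg f$.

Affirmative answers for restricted classes of coverings can be found in
\cite{ACGH} and \cite{BB}. Landesman and Litt \cite{LL} discovered that the
answer is negative in genus two: every curve of genus two has an \'etale
covering of degree $36$ all of whose fibres move. Their construction is
specific to that genus, and we know of no counterexample with $g\ge3$ in the
literature. The higher genus case has drawn attention through its connection
with the Putman--Wieland conjecture on mapping class groups, see \cite{LL2} and
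\cite{Litt}.

In this paper we settle the problem for all curves of genus $g\ge2$.
Theorem~\ref{prill} gives an \'etale covering of degree at most $g^{g+1}$ all
of whose fibres move; for $g=2$ the degree is $8$. Our main result,
Theorem~\ref{main}, goes much further. For every $k$ there is a single \'etale
covering $f:X\to Y$ such that $f^*L$ is $k$-very ample for \emph{every} line
bundle $L$ of positive degree on $Y$. Thus each fibre of $f$ is a hyperplane
section of some embedding of $X$.

Both results rest on a construction of Raynaud \cite{Ray}, who used isogenies
of the Jacobian to produce semistable vector bundles of slope $g/n$ all of
whose twists of degree zero have sections. We observe that for $n=g$ these
sections become sections of pulled back line bundles on a cyclic \'etale
covering. They do not separate the sheets of that covering. To obtain
embeddings we carry out the construction on two curves of coprime genera and
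combine the results.

Section~1 sets up the coverings. Prill's problem is treated in Section~2 and
very ampleness in Section~3. The last section contains some consequences, and
examples which indicate the limits of the two theorems.

All varieties are complex. Curves are smooth, projective and connected, and
coverings are finite.

\section{Cyclic coverings and Jacobians}

A line bundle $L$ on a curve $X$ is \emph{$k$-very ample} if
$H^0(X,L)\to H^0(D,L|_D)$ is onto for every effective divisor $D$ of degree
$k+1$. On curves this is the same as $k$-jet ampleness. A tensor product
$L=A_1\otimes\dots\otimes A_k$ of very ample bundles is $k$-very ample. Indeed,
each $A_i(-x)$ is globally generated, hence so is $L(-D')$ for every effective
$D'$ of degree at most $k$. Subtracting the points of $D$ one at a time
therefore lowers $h^0$ at each step.

Let $M$ be a line bundle of exact order $n$ in the Picard group of a curve $Z$.
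Fix an isomorphism $M^n\cong\cO_Z$. The $n$-th roots of $1$ in the total space
of $M$ form a connected \'etale covering $\pi:X\to Z$, the \emph{cyclic
covering defined by $M$}. The tautological section $t$ of $\pi^*M$ has no
zeros, so $\pi^*M$ is trivial. At the $n$ points over $z\in Z$, the section $t$
takes $n$ distinct values in the line $M_z$. For every line bundle $H$ on $Z$
one has the eigenspace decomposition
\begin{equation}\label{dec}
   H^0(X,\pi^*H)=\bigoplus_{q=0}^{n-1}t^q\,\pi^*H^0(Z,H\otimes M^{-q}) .
\end{equation}
More generally, if $p$ is an abelian \'etale covering, then $p_*\cO$ is a
direct sum of distinct torsion line bundles.

Now let $C$ be a curve of genus $g\ge2$, embedded in its Jacobian $J$ by an
Abel--Jacobi map. Let $P$ be a line bundle representing the principal
polarization of $J$. We need three standard facts (see \cite[Chapter~11]{BL}):
the degree of $P|_C$ is $g$, the restriction $\Pic^0(J)\to\Pic^0(C)$ is an
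isomorphism, and $\pi_1(C)\to\pi_1(J)$ is onto. By the last of these, the
preimage $C_\varphi=\varphi^{-1}(C)$ under an isogeny $\varphi:A\to J$ is
connected. So
\[
   p:C_\varphi\to C
\]
is an abelian \'etale covering of degree $\deg\varphi$.

\begin{lemma}\label{root}
Let $\varphi:A\to J$ be an isogeny and $Q$ a line bundle on $A$ such that $Q^g$
is algebraically equivalent to $\varphi^*P$. Then there is a line bundle $M$ on
$C_\varphi$, with $M^g$ trivial, which has the following property. For every
line bundle $L$ of degree $d$ on $C$ there is a $\beta\in\Pic^0(A)$ with
\[
   p^*L\otimes M^{-d}\cong(Q^d\otimes\beta)|_{C_\varphi} .
\]
\end{lemma}

\begin{proof}
The assertion is unchanged if $Q$ is twisted by an element of $\Pic^0(A)$. As
this group is divisible, we may assume $Q^g\cong\varphi^*P$. Since $P|_C$ has
degree $g$ and $\Pic^0(C)$ is divisible, there is a line bundle $L_0$ of degree
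one on $C$ with $L_0^g\cong P|_C$. Put
\[
   M=p^*L_0\otimes Q^{-1}|_{C_\varphi} .
\]
Then $M^g\cong(\varphi^*P\otimes Q^{-g})|_{C_\varphi}$ is trivial. Any $L$ of
degree $d$ has the form $L_0^d\otimes\alpha|_C$ with $\alpha\in\Pic^0(J)$, and
$\beta=\varphi^*\alpha$ is as required.
\end{proof}

Note that $M$ does not depend on $L$. We will use two choices of
$(\varphi,Q)$.
\begin{itemize}
\item[(a)] $A=J$, the isogeny $\varphi$ is multiplication by $g$, and $Q=P^g$.
\item[(b)] Write $J=V/\Lambda$. Let $a_1,\dots,a_g,b_1,\dots,b_g$ be a
symplectic basis of $\Lambda$ for the Riemann form $E$ of $P$. Let $\Lambda'$
be spanned by the $a_i$ and the $gb_i$, and let $\varphi:A=V/\Lambda'\to J$ be
the natural map, which has degree $g^g$. The form $E/g$ is integral and
unimodular on $\Lambda'$. It is therefore the Riemann form of a principal
polarization $Q$ on $A$.
\end{itemize}

\section{Coverings with moving fibres}

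\begin{theorem}\label{prill}
Let $C$ be a curve of genus $g\ge2$. There is an \'etale covering $f:X\to C$,
of degree dividing $g^{g+1}$, such that $h^0(X,f^*L)\ge1$ for every
$L\in\Pic^1(C)$ and
\[
   h^0\bigl(X,f^*\cO_C(y)\bigr)\ge2\qquad\text{for every }y\in C .
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{root} with the choice (b). Let $n$ be the order of $M$, a
divisor of $g$. Let $\pi:X\to C_\varphi$ be the cyclic covering defined by $M$,
and put $f=p\circ\pi$. Then $\deg f=ng^g$.

Write $Q=\cO_A(\Xi)$ with $\Xi$ effective. Every bundle $Q\otimes\beta$ with
$\beta\in\Pic^0(A)$ is associated with a translate $\Xi+a$. For general
$a\in A$ this translate misses a given point of $C_\varphi$, so it cuts out an
effective divisor on $C_\varphi$. By semicontinuity,
$(Q\otimes\beta)|_{C_\varphi}$ has a non-zero section for every $\beta$. The
lemma now gives
\begin{equation}\label{nonzero}
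   H^0(C_\varphi,p^*L\otimes M^{-1})\ne0\qquad\text{for every }L\in\Pic^1(C).
\end{equation}
Since $\pi^*M$ is trivial, the first assertion follows.

We claim that $n\ge2$. Write $p_*\cO_{C_\varphi}=\bigoplus\chi$, a finite sum
of torsion line bundles. If $M$ were trivial, then by \eqref{nonzero} each
$L\in\Pic^1(C)$ would have an effective twist $L\otimes\chi$. So $\Pic^1(C)$
would be a finite union of translates of $C$, which is impossible for $g\ge2$.

Finally take $H=p^*\cO_C(y)$ in \eqref{dec}. The summand with $q=0$ is non-zero
because $y$ is an effective divisor. The summand with $q=1$ occurs because
$n\ge2$, and it is non-zero by \eqref{nonzero}.
\end{proof}

\begin{remark}
The bundle $p_*(Q|_{C_\varphi})$ has rank $g^g$ and slope one. It is a form of
Raynaud's bundle \cite{Ray}, and \eqref{nonzero} is its well-known
non-vanishing property. What matters for Prill's problem is that its twist by
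$L_0^{-1}$, which is $p_*M^{-1}$, has finite monodromy.
\end{remark}

\section{Coverings with very ample fibres}

We now prescribe the positivity of the pull-backs.

\begin{theorem}\label{main}
Let $Y$ be a curve of genus at least two and $k$ a positive integer. There is
an \'etale Galois covering $f:X\to Y$, with solvable group, such that $f^*L$ is
$k$-very ample for every line bundle $L$ of positive degree on $Y$. The degree
of $f$ is bounded in terms of $k$ and the genus of $Y$.
\end{theorem}

With the choice (a), Lemma~\ref{root} makes $p^*L$ very ample up to a torsion
line bundle when $g\ge3$. A cyclic covering removes the torsion, but the
sections obtained in this way all lie in one summand of \eqref{dec}. So we need
a second summand to be globally generated.

We prepare the proof with two lemmas. The first is a variant of the case $k=1$
of \cite[Theorem~2.2]{BDS}, where $H_1$ itself is assumed to be very ample.
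Points in one fibre are separated by the same argument as there.

\begin{lemma}\label{two}
Let $q_i:Z\to Z_i$, $i=1,2$, be morphisms of curves such that
$(q_1,q_2):Z\to Z_1\times Z_2$ is a closed embedding. Let $A_i$ be very ample
on $Z_i$, and put $H_i=q_i^*A_i$. Suppose that $M=H_1\otimes H_2^{-1}$ has
finite order, and let $\pi:X\to Z$ be the cyclic covering defined by $M$. Then
$\pi^*H_1$ is very ample.
\end{lemma}

\begin{proof}
Multiplication by $t$ identifies $\pi^*H_2$ with $\pi^*H_1$. Let $W\subset X$
be a subscheme of length two. We have to show that the sections of $\pi^*H_1$
surject onto $H^0(W,\pi^*H_1|_W)$.

\emph{Case 1.} Suppose that $\pi$ embeds $W$ in $Z$. A subscheme of length two
in $Z_1\times Z_2$ is embedded by at least one of the projections. So
$q_i\circ\pi$ embeds $W$ in $Z_i$ for some $i$, and the sections pulled back
from $A_i$ suffice.

\emph{Case 2.} Suppose that $\pi$ does not embed $W$. As $\pi$ is \'etale, $W$
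consists of two distinct points $x,x'$ over the same point $z\in Z$. Both $H_i$
are globally generated, so we can choose $s_i\in H^0(Z,H_i)$ with
$s_i(z)\ne0$. Trivialize $H_1$ and $H_2$ at $z$. The values of the sections
$\pi^*s_1$ and $t\,\pi^*s_2$ at $x$ and $x'$ form a matrix with determinant
\[
   s_1(z)\,s_2(z)\,\bigl(t(x')-t(x)\bigr)\ne0 . \qedhere
\]
\end{proof}

Call an \'etale covering $v:X\to C$ \emph{amplifying} if $v^*L$ is very ample
for every line bundle $L$ of positive degree on $C$. It is enough to check this
in degree one, since a bundle of degree $d\ge1$ is a tensor product of $d$
bundles of degree one.

\begin{lemma}\label{amp}
Every curve $C$ of genus $g\ge3$ has an amplifying covering which is a
composition of abelian \'etale coverings, and whose degree is bounded in terms
of $g$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Apply Lemma~\ref{root} to $C$ with the choice (a). We obtain an
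abelian \'etale covering $p_1:Z_1\to C$ and a line bundle $M_1$ on $Z_1$ with
$M_1^g$ trivial. For each $L\in\Pic^1(C)$ the bundle
\[
   A_1=p_1^*L\otimes M_1^{-1}
\]
is the restriction to $Z_1\subset J$ of some $P^g\otimes\beta$. The latter is
the $g$-th power of an ample bundle, and $g\ge3$. It is therefore very ample by
the theorem of Lefschetz \cite[Theorem~4.5.1]{BL}, and so is $A_1$.

\emph{Step 2.} Choose a connected \'etale double covering $u:C'\to C$. The
genus of $C'$ is $g'=2g-1$. Apply Lemma~\ref{root} to $C'$, again with the
choice (a). This gives an abelian \'etale covering $p':Z_2\to C'$ and a line
bundle $M'$ on $Z_2$ whose order divides $g'$. Put $p_2=u\circ p'$ and
$M_2=(M')^2$. For $L\in\Pic^1(C)$ the bundle $u^*L$ has degree two. Hence
\[
   A_2=p_2^*L\otimes M_2^{-1}
\]
is the restriction of the $2g'$-th power of an ample bundle on the Jacobian of
$C'$. So $A_2$ is very ample as well.

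\emph{Step 3.} Let $Z$ be a connected component of $Z_1\times_CZ_2$. Denote by
$q_i:Z\to Z_i$ the projections and by $h:Z\to C$ the structure map, which is
\'etale. The map $(q_1,q_2)$ is a closed embedding. Put
\[
   N_i=q_i^*M_i,\qquad M=N_1^{-1}\otimes N_2 .
\]
The order of $M$ divides $g(2g-1)$. Let $\pi:X\to Z$ be the cyclic covering
defined by $M$, and put $v=h\circ\pi$. None of these data depends on $L$. Since
$N_1^g$ and $N_2^{2g-1}$ are trivial, we have
\[
   M^{2g-1}\cong N_1^{1-2g}\cong N_1 .
\]
In particular $\pi^*N_1$ is trivial.

Now let $L\in\Pic^1(C)$, and set $H_i=q_i^*A_i=h^*L\otimes N_i^{-1}$. Then
$H_1\otimes H_2^{-1}\cong M$, so $\pi^*H_1$ is very ample by Lemma~\ref{two}.
But $\pi^*H_1\cong v^*L$. Thus $v$ is amplifying.

Each map in the chain $X\to Z\to Z_2\to C'\to C$ is an abelian \'etale
covering, the second being a component of a base change of $p_1$. The degree of
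$v$ is at most $2g^{2g+1}(2g-1)^{4g-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $k\ge2$. Let $u:C\to Y$ be a connected cyclic \'etale covering of
degree $k$. Then $C$ has genus at least three, so Lemma~\ref{amp} provides an
amplifying covering $v:X_0\to C$. Let $f:X\to Y$ be the Galois closure of
$u\circ v$, with group $G$. It is \'etale, of degree at most $(k\deg v)!$. The
group $G$ is solvable, because $u\circ v$ is a composition of abelian
coverings. Write $X_0=X/G_0$, and let $w:X\to X_0$ be the quotient map. The
conjugates of $G_0$ have trivial intersection.

We claim that $v\circ w:X\to C$ is again amplifying. Let $B$ be a line bundle
of positive degree on $C$, and let $W\subset X$ be a subscheme of length two.
There is a $\gamma\in G$ such that $w\circ\gamma$ embeds $W$ in $X_0$. Indeed,
if $f$ embeds $W$, then any $\gamma$ will do. Otherwise $W=\{x,\delta x\}$ with
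$1\ne\delta\in G$. Since $G$ acts freely, it then suffices to choose $\gamma$
with $\gamma\delta\gamma^{-1}\notin G_0$.

As $u$ is Galois, $\gamma$ induces an automorphism $\bar\gamma$ of $C$ with
$v\circ w\circ\gamma=\bar\gamma\circ v\circ w$. Hence
\[
   (v\circ w)^*B\cong(w\circ\gamma)^*\bigl(v^*(\bar\gamma^{-1})^*B\bigr).
\]
The bundle $v^*(\bar\gamma^{-1})^*B$ is very ample on $X_0$, so its sections
separate $W$. This proves the claim.

Finally, let $L$ have positive degree on $Y$. Then $\deg u^*L\ge k$, so we can
write $u^*L\cong B_1\otimes\dots\otimes B_k$ with all $B_i$ of positive degree.
By the claim, $f^*L$ is a tensor product of $k$ very ample line bundles. It is
therefore $k$-very ample.
\end{proof}

\section{Examples and applications}

The link between Prill's problem and mapping class groups goes through the
generic global generation of $f_*\omega_X$, for coverings $f$ of a fixed
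topological type (see \cite{LL}, \cite{LL2} and \cite{Litt}). One might hope
that this property holds as soon as the complex structure is general and the
genus is large. It fails in every genus.

\begin{corollary}\label{ggg}
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$. There is a finite
unramified covering of $\Sigma$ with the following property. For every complex
structure $Y$ on $\Sigma$, with induced covering $f:X\to Y$, the bundle
$f_*\omega_X$ is not generated by its global sections at any point of $Y$.
\end{corollary}

\begin{proof}
The group $\pi_1(\Sigma)$ has finitely many subgroups of index at most
$g^{g+1}$. Take the covering given by their intersection. For any complex
structure it dominates the covering of Theorem~\ref{prill}, so
$h^0(X,f^*\cO_Y(y))\ge2$ for all $y$. The cokernel of the evaluation map
$H^0(X,\omega_X)\to H^0(f^{-1}(y),\omega_X|_{f^{-1}(y)})$ has dimension
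\[
   h^1\bigl(X,\omega_X\otimes f^*\cO_Y(-y)\bigr)-h^1(X,\omega_X)
   =h^0\bigl(X,f^*\cO_Y(y)\bigr)-1\ge1 . \qedhere
\]
\end{proof}

Generic global generation is only a sufficient condition for the conclusion of
the Putman--Wieland conjecture, and we make no claim about the conjecture
itself.

Theorem~\ref{main} also applies to roots of the canonical bundle.

\begin{corollary}
For every curve $Y$ of genus at least two and every $r\ge1$, there are an
\'etale covering $X\to Y$ and a projective embedding of $X$ with
$\omega_X\cong\cO_X(r)$.
\end{corollary}

\begin{proof}
Let $C\to Y$ be \'etale of degree $r$. Then $r$ divides $\deg\omega_C$, so
$\omega_C\cong B^r$ for some $B$ of positive degree. Choose an \'etale covering
$f:X\to C$ with $f^*B$ very ample. Then $\omega_X\cong(f^*B)^r$.
\end{proof}

The covering in Theorem~\ref{prill} consists of two abelian steps. The
following well-known computation shows that one step is never enough.

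\begin{example}
Let $f:X\to Y$ be an abelian \'etale covering, where $Y$ has genus $g\ge2$, and
write $f_*\cO_X=\bigoplus\chi$. For non-trivial $\chi$ we have
$h^0(\omega_Y\otimes\chi^{-1})=g-1>0$. So a general $y\in Y$ is not a base
point of $\omega_Y\otimes\chi^{-1}$, which by Riemann--Roch means
$h^0(\chi(y))=0$. Therefore $h^0(X,f^*\cO_Y(y))=1$ for general $y$.
\end{example}

Our last example shows that Theorem~\ref{main} does not extend to surfaces,
even to those embedded in abelian varieties.

\begin{example}
Let $C$ be a non-hyperelliptic curve of genus $g\ge3$. Its symmetric square $S$
embeds in the Jacobian, and $\pi_1(S)=H_1(C,\mathbb Z)$. For a line bundle $B$
on $C$, the bundle $B\boxtimes B$ descends to a line bundle $T_B$ on $S$. It
satisfies $H^0(S,T_B)=\Sym^2H^0(C,B)$, and it is ample if $\deg B>0$. Every
connected \'etale covering $f:X\to S$ is abelian, and $f_*\cO_X$ is a sum of
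bundles $T_\chi$ with $\chi\in\Pic^0(C)$ of finite order. Hence
\[
   H^0(X,f^*T_B)=\bigoplus_\chi\Sym^2H^0(C,B\otimes\chi).
\]
Choose $B\in\Pic^1(C)$ outside the countably many torsion translates of $C$.
Then the ample bundle $T_B$ has no non-zero section on any \'etale covering
of~$S$.
\end{example}

\end{document}
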